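\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[parfill]{parskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\by}{\bar{y}}
\DeclareMathOperator{\dist}{dist}

\title{Convex Approximation and Optimal Transport on Low-Dimensional Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many algorithms and estimators owe their efficiency to the fact that convex functions are easy to approximate. A Lipschitz convex function on the unit ball of $\RE^d$ is within $\delta$ of a maximum of $O(\delta^{-d/2})$ affine functions, and the metric entropy of such functions has the same order. When the data lie on a set of dimension $a<d$, the exponent drops to $a/2$ if the set is a smooth manifold. For Lipschitz manifolds and fractals, the known upper bound is only $\min(a,d/2)$.

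In this paper, we determine the exact worst-case exponent $s$ for all $a$ and $d$, with bounds that match up to constant factors. It lies strictly between $a/2$ and $\min(a,d/2)$, and it equals $a(1-2^{-d/a})$ when $a$ is an integer dividing $d$. The proof blends the supporting hyperplanes of the function, covers the set by the ellipsoids that the blend induces, and counts each ellipsoid at a scale suited to its shape.

As a consequence, when one of two measures has $a$-dimensional support and $s>2$, the empirical quadratic transport cost converges at the sharp rate $n^{-1/s}$, and no estimator improves on this by more than a logarithmic factor. We also obtain the sharp bias of entropic regularization and the minimax rate of convex regression on such sets.
\end{abstract}

\section{Introduction}

Data in a high-dimensional space often occupy a set of much lower dimension, and one hopes that the cost of processing them depends on the smaller number. This is well understood for methods that rely only on Lipschitz continuity. It is less clear for methods that rely on convexity, since convexity is a property of the ambient space.

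To be precise, let $B$ be the unit ball of $\RE^d$, and fix $0<a\le d$ and $K\ge 2^d$. We call a compact set $X\subseteq B$ \emph{$a$-dimensional} if, for each $0<\rho\le1$, it can be covered by at most $K\rho^{-a}$ balls of radius $\rho$. Let $\CC$ be the class of convex $1$-Lipschitz functions $\varphi:\RE^d\to\RE$ with $|\varphi(0)|\le1$. The \emph{entropy} $H(X,\delta)$ is the logarithm of the least number of parts into which $\CC$ can be divided so that two functions in the same part differ by at most $\delta$ on $X$. Throughout, $d$, $a$ and $K$ are constants.

Classical results of Dudley~\cite{Dud74} and Bronshtein~\cite{Bro76} give $H(B,\delta)=\Theta(\delta^{-d/2})$. This bound is behind the rate $n^{-2/d}$ for estimating a smooth transport cost from $n$ samples~\cite{CRL20,MNW24}. Hundrieser, Staudt and Munk~\cite{HSM24} showed that the rate adapts to the simpler of the two measures, a principle they call \emph{lower complexity adaptation}. In high dimensions, they obtain $n^{-2/a}$ when one measure lies on a twice differentiable $a$-manifold. For rougher supports they obtain $n^{-1/a}$, an estimate that makes no use of the smoothness of the cost. The same gap appears elsewhere. The known rate for convex regression in intrinsic dimension $a$ is that of Lipschitz regression~\cite{Bal22}. The general bounds on the bias of entropic transport have leading constants $a$ and $d/2$~\cite{CPT23,EN24}.

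This raises the question that we answer here: \emph{How much does convexity help on a set of dimension $a$, if the set is not smooth?} To our knowledge, no exponent below $\min(a,d/2)$ was known for general sets, and the smooth exponent $a/2$ had not been ruled out. Neither is the right answer.

\subsection{On Combs and Grids}\label{sec:grid}

A planar example shows why the smooth exponent fails. Arrange $\delta^{-1/2}$ vertical teeth of height $\delta^{1/2}$ along a unit segment, and place points at spacing $\delta^{3/4}$ on each tooth. This comb has length $O(1)$. The convex function $x_1^2+\delta^{-1/2}x_2^2$ has bounded gradient on it, and it bends by about $\delta$ between any two neighboring points. So about $\delta^{-3/4}$ affine pieces are needed, where a smooth curve would need $\delta^{-1/2}$. In three dimensions each tooth can carry smaller teeth, and so on.

The general construction uses the following numbers. Write $a=m+f$, where $m=\lfloor a\rfloor$. Put $\tau_j=1$ for $j\le0$, and define
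\begin{equation}\label{eq:tau}
 2\tau_j=(1-f)\,\tau_{j-m}+f\,\tau_{j-m-1}\quad(j\ge1),
 \qquad\qquad s=\sum_{j=1}^d\tau_j .
\end{equation}
For $m=0$ the recurrence gives $\tau_j=(a/(1+a))^j$. In all cases $0<\tau_j\le1/2$ for $j\ge1$. If $a$ is an integer and $d=qa+r$ with $0\le r<a$, then $\tau_j=2^{-\lceil j/a\rceil}$ and
\begin{equation}\label{eq:integer}
 s=a\,(1-2^{-q})+r\,2^{-q-1}.
\end{equation}

For small $\delta$, let $N_j=2\lfloor\delta^{-\tau_j}/8\rfloor$ and $G=\prod_{j=1}^d\{0,\dots,N_j-1\}$, so that $N=|G|=\Theta(\delta^{-s})$. For $k\in G$, define two points of $B$ by
\[
 x_k=d^{-1/2}\big(\delta^{1-\tau_j}k_j\big)_{j=1}^d,\qquad
 y_k=d^{-1/2}\big(\delta^{\tau_j}k_j\big)_{j=1}^d .
\]
Setting $\eta=\delta/d$, we have
\begin{equation}\label{eq:pairing}
 x_k\cdot y_l=\eta\;k\cdot l .
\end{equation}
Thus the two grids pair with each other exactly as the integer grid pairs with itself. The first of them is nonetheless thin.

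\begin{lemma}\label{lem:grid}
The set $X_\delta=\{x_k:k\in G\}$ is $a$-dimensional. If $a$ is an integer, it lies on the graph of an $O(1)$-Lipschitz map over an $a$-dimensional subspace.
\end{lemma}

\begin{proof}
Write $\rho=\delta^{1-w}$ with $w\le1$. The $j$th coordinate takes at most $\delta^{-\tau_j}$ values, all within an interval of length $\delta^{1-2\tau_j}/\sqrt d$. They can be covered by at most $2\delta^{-e_j}$ intervals of length $\rho/\sqrt d$, where
\[
 e_j=\min\{\tau_j,(2\tau_j-w)_+\}=(2\tau_j-w)_+-(\tau_j-w)_+ .
\]
Let $\chi_j=(\tau_j-w)_+$, which equals $1-w$ for $j\le0$. By Eq.~\eqref{eq:tau} and convexity, $e_j\le(1-f)\chi_{j-m}+f\chi_{j-m-1}-\chi_j$. The sum telescopes, giving
\[
 \sum_{j=1}^d e_j\le\big((1-f)m+f(m+1)\big)(1-w)=a(1-w).
\]
Hence $2^d\rho^{-a}$ balls of radius $\rho$ suffice.

Now let $a$ be an integer, and group the coordinates by their index modulo $a$. Let $\ell_j=\delta^{1-\tau_j}/\sqrt d$ be the spacing of coordinate $j$. Since $\tau_{j+a}=\tau_j/2$, we have $N_{j+a}\ell_{j+a}\le\ell_j/4$, and in particular $\ell_{j+a}\le\ell_j/8$. If two grid points first differ within a group at coordinate $j$, their later differences in that group total at most $\ell_j/2$ in absolute value. So the orthogonal projection onto the span of the $a$ indicator vectors of the groups shrinks distances in $X_\delta$ by at most a constant factor. The remaining components are Lipschitz functions of this projection, and we extend each of them to the whole span.
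\end{proof}

\subsection{Main Results}

Our main theorem says that these grids are the worst case.

\begin{theorem}\label{thm:main}
Let $X\subseteq B$ be $a$-dimensional, let $0<\delta\le1/2$, and let $s$ be given by Eq.~\eqref{eq:tau}.
\begin{description}
\item[$(i)$] For every $\varphi\in\CC$, the set $X$ can be covered by $O(\delta^{-s})$ ellipsoids such that
\[
 (x-x')\cdot(y-y')\le\delta
\]
whenever $x,x'$ lie in the same ellipsoid, $y\in\partial\varphi(x)$ and $y'\in\partial\varphi(x')$. In particular, a maximum of $O(\delta^{-s})$ supporting affine functions is within $\delta$ of $\varphi$ on $X$.
\item[$(ii)$] $H(X,\delta)=O(\delta^{-s})$.
\end{description}
For every small $\delta$, these bounds are attained up to constant factors by some $a$-dimensional set. If $a$ is an integer, this set can be taken on a Lipschitz graph of dimension $a$.
\end{theorem}

For $a=d$ we recover $s=d/2$. For $a<d$ we show in Section~\ref{sec:exponent} that $a/2<s<\min(a,d/2)$. For example, Lipschitz $4$-manifolds have $s=3$ in $\RE^8$ and $s=7/2$ in $\RE^{12}$, whereas smooth ones have exponent $2$ in both.

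To state the consequences, let $Y$ be a compact metric space. Call a continuous cost $c:B\times Y\to\RE$ \emph{semiconcave} if, for some constant $\Lambda$, the functions $x\mapsto\Lambda\|x\|^2-c(x,y)$ are convex and uniformly Lipschitz on $B$. Examples are the costs $\|x-y\|^p$ with $p\ge2$ and $Y=B$. Let $T(\mu,\nu)$ be the minimum of $\int c\,d\pi$ over couplings $\pi$ of $\mu$ and $\nu$. Let $\mu_n$ and $\nu_n$ be the empirical measures of $n$ independent samples from each.

\begin{theorem}\label{thm:ot}
Let $c$ be semiconcave, let $\mu$ have $a$-dimensional support, and let $\nu$ be any probability measure on $Y$. Then, with constants that also depend on $c$,
\[
 \EE\,|T(\mu_n,\nu_n)-T(\mu,\nu)|=
 \begin{cases}
 O(n^{-1/2})&\text{if } s<2,\\
 O(n^{-1/2}\log n)&\text{if } s=2,\\
 O(n^{-1/s})&\text{if } s>2.
 \end{cases}
\]
For $c=\|x-y\|^2$, $Y=B$ and $s>2$, the worst case over such $\mu$ and $\nu$ is $\Theta(n^{-1/s})$. Moreover, every estimator of $T(\mu,\nu)$ has worst-case expected error $\Omega(n^{-1/s}/\log n)$.
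\end{theorem}

The \emph{entropic cost} $T_\eps(\mu,\nu)$ is the minimum of $\int c\,d\pi+\eps\,\mathrm{KL}(\pi\,\|\,\mu\otimes\nu)$ over the same couplings. In \emph{convex regression}, we observe $n$ independent points drawn from $\mu$, together with the values of an unknown $\varphi\in\CC$ at these points, perturbed by independent standard Gaussian noise.

\begin{theorem}\label{thm:more}
Take the worst case over all $\mu$ with $a$-dimensional support.
\begin{description}
\item[$(i)$] For $c=\|x-y\|^2$, and in the worst case over $\nu$ on $B$,
\[
 T_\eps(\mu,\nu)-T(\mu,\nu)=s\,\eps\log(1/\eps)+O(\eps)\qquad\text{as }\eps\to0.
\]
\item[$(ii)$] The minimax squared $L^2(\mu)$ risk of convex regression is $\Theta(n^{-2/(2+s)})$.
\end{description}
\end{theorem}

Several of our tools have a history. Abdelkader and Mount used maximal packings of shape-adapted (Macbeath) ellipsoids to approximate convex bodies~\cite{AbM18}, and attached a supporting hyperplane to each ellipsoid of such a cover to approximate a distance function~\cite{AbM23}. Our ellipsoids play the same role. We define them through the logarithmic Laplace transform, as in the work of Klartag~\cite{Kla06} and Bubeck and Eldan~\cite{BuE15}. Counting patches in the coordinate ``position plus gradient'' goes back to Minty~\cite{Min62} and Dudley~\cite{Dud74}. What is new is to weight position against gradient differently for ellipsoids of different shapes, and to solve the resulting optimization exactly.

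Section~\ref{sec:blend} defines the blend and its ellipsoids. Section~\ref{sec:cover} counts the ellipsoids and bounds the entropy. Section~\ref{sec:apps} derives the applications and the lower bounds. One numerical lemma is deferred to Section~\ref{sec:exponent}.

\section{Blending Supporting Hyperplanes}\label{sec:blend}

We begin with a normalization. Replace each $\varphi\in\CC$ by $(\varphi+\|\cdot\|)/2$. This halves the differences between functions. By monotonicity of the subgradients of the norm, it reduces the products in Theorem~\ref{thm:main}$(i)$ by at most a factor of two. So for the upper bounds we may assume that $\varphi\in\CC$ is \emph{normalized}, meaning that $\partial\varphi(0)$ contains a ball of radius $1/2$.

Let $\varphi^*$ be the Legendre transform of $\varphi$. Its domain lies in $B$ and has nonempty interior. We have $\varphi(x)=\max_y\,(x\cdot y-\varphi^*(y))$, and the maximizers form the set $\partial\varphi(x)$. Given a \emph{scale} $0<\delta\le1/2$, we replace this hard choice of a slope by the probability density
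\[
 \omega_x(y)\ \propto\ \exp\Big(\frac{x\cdot y-\varphi^*(y)}{\delta}\Big).
\]
These weights form a smooth partition of unity in $x$, indexed by the slopes $y$. Each $\omega_x$ is log-concave and supported in $B$. Let $\by(x)$ be its mean and $\Sigma(x)$ its covariance matrix. Then $0\prec\Sigma(x)\preceq I$, and differentiation under the integral gives
\begin{equation}\label{eq:deriv}
 D\by(x)=\Sigma(x)/\delta .
\end{equation}
We measure displacements $h$ and slopes $y$ at $x$ by the \emph{local norms}
\[
 \|h\|_x=\|\Sigma(x)^{1/2}h\|/\delta,\qquad \|y\|_x^*=\|\Sigma(x)^{-1/2}y\|,
\]
which satisfy $|h\cdot y|\le\delta\,\|h\|_x\|y\|_x^*$.

We need one standard fact (see~\cite{LoV07,KiS16}). There are constants $c_0,C_0>0$, depending only on $d$, such that every upper semicontinuous log-concave density $\omega$ on $\RE^d$ with mean zero and identity covariance satisfies
\begin{equation}\label{eq:envelope}
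 \omega(z)\ge c_0\ \text{ for }\|z\|\le c_0,\qquad\qquad \omega(z)\le C_0e^{-c_0\|z\|}\ \text{ for all }z .
\end{equation}

\begin{lemma}[Stability]\label{lem:stable}
There are constants $r_0,C>0$, depending only on $d$, with $Cr_0\le1/2$, such that the following hold for every normalized $\varphi$ and every $x$.
\begin{description}
\item[$(i)$] If $\|h\|_x=\beta\le r_0$, then $\|\by(x+h)-\by(x)\|_x^*\le C\beta$ and
\[
 (1-C\beta)\,\Sigma(x)\preceq\Sigma(x+h)\preceq(1+C\beta)\,\Sigma(x).
\]
\item[$(ii)$] Every $y\in\partial\varphi(x)$ satisfies $\|y-\by(x)\|_x^*\le C$.
\item[$(iii)$] If $\by'$ and $\Sigma'$ are the mean and covariance at scale $\delta/2$, then $\|\by'(x)-\by(x)\|_x^*\le C$ and $\Sigma(x)/C\preceq\Sigma'(x)\preceq C\,\Sigma(x)$.
\item[$(iv)$] If $\delta=1/2$ and $x\in B$, then $\Sigma(x)\succeq I/C$.
\end{description}
\end{lemma}

\begin{proof}
In the variable $z=\Sigma(x)^{-1/2}(y-\by(x))$, the density $\omega_x$ becomes a density $\omega$ satisfying Eq.~\eqref{eq:envelope}.

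For $(i)$, passing from $x$ to $x+h$ multiplies $\omega$ by $e^{k\cdot z}$, up to normalization, where $k=\Sigma(x)^{1/2}h/\delta$ has length $\beta$. If $\beta\le c_0/2$, then $|e^{k\cdot z}-1|\le\beta\|z\|e^{c_0\|z\|/2}$. So the moments of orders zero, one and two change by $O(\beta)$.

For $(ii)$, a subgradient is a maximum point of $\omega_x$. By Eq.~\eqref{eq:envelope}, every maximum point of $\omega$ has norm $O(1)$.

For $(iii)$, halving the scale replaces $\omega$ by a multiple of $\omega^2$. This density obeys Eq.~\eqref{eq:envelope} with other constants. Hence its mean is bounded, and its variance in every direction is bounded above and below.

For $(iv)$, we have $\varphi^*\ge-\varphi(0)$ everywhere, with equality on $\partial\varphi(0)$. Since $|x\cdot y|\le1$ for $y\in B$, the density $\omega_x$ is at least a positive constant on a ball of radius $1/2$.
\end{proof}

\section{Approximation on a Low-Dimensional Set}\label{sec:cover}

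\subsection{Packing and Covering Ellipsoids}

Fix a normalized $\varphi$ and a scale $\delta$. For $x\in X$, define the \emph{covering ellipsoid} and the \emph{packing ellipsoid}
\[
 E(x)=\{x+h:\|h\|_x\le r_0\},\qquad E'(x)=\{x+h:\|h\|_x\le r_0/4\}.
\]
A \emph{packing} is a set $P\subseteq X$ whose packing ellipsoids are pairwise disjoint. Since $\Sigma\preceq I$, each of these contains a ball of radius $r_0\delta/4$. So packings have bounded size, and a maximal one exists.

\begin{lemma}\label{lem:cover}
If $P$ is a maximal packing, the ellipsoids $E(p)$ with $p\in P$ cover $X$. Whenever $x,x'\in E(p)$, $y\in\partial\varphi(x)$ and $y'\in\partial\varphi(x')$, we have $(x-x')\cdot(y-y')=O(\delta)$.
\end{lemma}

\begin{proof}
For $x\in X$, maximality gives $p\in P$ and a point $z\in E'(x)\cap E'(p)$. Lemma~\ref{lem:stable}$(i)$ gives $\Sigma(p)\preceq2\Sigma(z)\preceq4\Sigma(x)$. Therefore
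\[
 \|x-p\|_p\le\|z-p\|_p+2\|z-x\|_x\le 3r_0/4 .
\]
For the second claim, parts $(i)$ and $(ii)$ of that lemma show that $y$ and $y'$ are within $O(1)$ of $\by(p)$ in the norm $\|\cdot\|_p^*$, while $\|x-x'\|_p\le2r_0$.
\end{proof}

\subsection{Counting by Shape}

Let $\sigma_1^2,\dots,\sigma_d^2$ be the eigenvalues of $\Sigma(x)$. The \emph{shape} of $x$ is the vector $t(x)\in[0,1]^d$ with entries $t_j=\min\{1,\log\sigma_j/\log\delta\}$. For $w\in[0,1]$ and $t\in[0,1]^d$, define
\[
 h_w(t_j)=\min\{t_j,(w-t_j)_+\},\qquad\qquad V(t,w)=a(1-w)+\sum_{j=1}^d h_w(t_j).
\]
The first term of $V$ is the exponent needed to cover $X$ by balls of radius $\delta^{1-w}$. The next lemma shows that the second term bounds the exponent for packing ellipsoids of shape $t$ into one such ball.

\begin{lemma}\label{lem:volume}
For every packing $P$ and every $w\in[0,1]$, we have $\sum_{p\in P}\delta^{V(t(p),w)}=O(1)$.
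\end{lemma}

\begin{proof}
Let $\rho=\delta^{1-w}$, and consider the map $Z(x)=x/\rho+\by(x)$. By Eq.~\eqref{eq:deriv}, its derivative $I/\rho+\Sigma(x)/\delta$ is positive definite, so $Z$ is injective.

Fix a ball $D$ of radius $\rho$. For $p\in P\cap D$, let $R(p)$ be the part of $E'(p)$ within distance $\rho$ of $p$. These regions are disjoint and lie in the ball of radius $2\rho$ concentric with $D$. Since $\|\by\|\le1$, their images under $Z$ are disjoint subsets of a ball of radius $3$.

The region $R(p)$ has volume $\Omega(\prod_j\min\{\rho,\delta/\sigma_j\})$, where the $\sigma_j$ are taken at $p$. Throughout this region $\Sigma\succeq\Sigma(p)/2$. So the volume of $Z(R(p))$ is at least a constant times
\[
 \prod_{j=1}^d\ \min\Big\{\rho,\frac{\delta}{\sigma_j}\Big\}\cdot\Big(\frac1\rho+\frac{\sigma_j^2}{\delta}\Big).
\]
If $\sigma_j\le\delta^w$, the $j$th factor is at least $1$. Otherwise $\sigma_j=\delta^{t_j}$ with $t_j<w$, and the factor equals $\delta^{w-t_j}+\delta^{t_j}$. In both cases it is at least $\delta^{h_w(t_j)}$. Comparing volumes, we obtain
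\[
 \sum_{p\in P\cap D}\ \prod_{j=1}^d\delta^{h_w(t_j(p))}=O(1).
\]
It remains to sum over the at most $K\delta^{-a(1-w)}$ balls that cover $X$.
\end{proof}

We are free to count each ellipsoid with the value of $w$ that suits it best. The following lemma, proved in Section~\ref{sec:exponent}, says that some value always achieves the exponent $s$. Its distance term will prevent a logarithmic loss when we sum over $w$.

\begin{lemma}\label{lem:exponent}
There are a finite set $W\subset[0,1]$ and a constant $c_1>0$ such that, for every $t\in[0,1]^d$, some $w\in[0,1]$ satisfies
\[
 V(t,w)\le s-c_1\dist(w,W).
\]
\end{lemma}

\begin{lemma}\label{lem:count}
Every packing has $O(\delta^{-s})$ points.
\end{lemma}

\begin{proof}
Let $L=\lceil\log_2(1/\delta)\rceil$, so that $1/2\le\delta^{1/L}\le2^{-1/2}$. Assign to each $p\in P$ the value from Lemma~\ref{lem:exponent}, rounded to the nearest multiple $w$ of $1/L$. Both sides of that lemma are $O(1)$-Lipschitz in $w$, so
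\[
 \delta^{V(t(p),w)}=\Omega\big(\delta^{\,s-c_1\dist(w,W)}\big).
\]
By Lemma~\ref{lem:volume}, at most $O(\delta^{-s}\delta^{c_1\dist(w,W)})$ points are assigned to $w$. The sum of $\delta^{c_1\dist(w,W)}$ over the multiples of $1/L$ is bounded by $2|W|$ geometric series of ratio $2^{-c_1/2}$, and so it is $O(1)$.
\end{proof}

Lemmas~\ref{lem:cover} and~\ref{lem:count}, applied at a small constant multiple of $\delta$, give the cover in Theorem~\ref{thm:main}$(i)$. For the affine approximation, choose one point $x'$ and one subgradient $y'\in\partial\varphi(x')$ in each ellipsoid. For any $x$ in that ellipsoid and $y\in\partial\varphi(x)$,
\[
 0\le\varphi(x)-\varphi(x')-y'\cdot(x-x')\le(y-y')\cdot(x-x')\le\delta .
\]

\subsection{Entropy through Refinement}

Listing the affine pieces would bound the entropy with an extra factor of $\log(1/\delta)$. To avoid it, we describe a function one scale at a time, and we describe its ellipsoids along with its values. Subscripts now indicate the function being blended.

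A set of normalized functions is an \emph{$A$-cluster at scale $\delta$} if any two members $\varphi,\psi$ satisfy, for all $x\in X$,
\[
 \Sigma_\varphi(x)\preceq(1+A)\,\Sigma_\psi(x),\qquad
 \|\by_\varphi(x)-\by_\psi(x)\|^*_{\varphi,x}\le A,\qquad
 |\varphi(x)-\psi(x)|\le A\delta .
\]

\begin{lemma}\label{lem:refine}
For any constant $A$, an $A$-cluster at scale $\delta$ can be divided into $\exp(O(\delta^{-s}))$ $1$-clusters at scale $\delta$.
\end{lemma}

\begin{proof}
Fix a member $\varphi_0$ of the cluster, and write $\by_0$ and $\Sigma_0$ for its means and covariances. Let $\beta>0$ be a small constant, to be chosen below. Start from the $O(\delta^{-s})$ covering ellipsoids $E(p)$ of a maximal packing for $\varphi_0$. In each set $X\cap E(p)$, take a maximal subset that is $(\beta/2)$-separated in the norm $\|\cdot\|_{\varphi_0,p}$. This yields a set $Q\subseteq X$ of $O(\beta^{-d}\delta^{-s})$ points such that every $x\in X$ has some $z\in Q$ with $\|x-z\|_{\varphi_0,z}\le\beta$.

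For each member $\varphi$ and each $z\in Q$, record the entries of
\[
 \Sigma_0(z)^{-1/2}\Sigma_\varphi(z)\Sigma_0(z)^{-1/2},\qquad
 \Sigma_0(z)^{-1/2}\big(\by_\varphi(z)-\by_0(z)\big),\qquad
 \frac{\varphi(z)-\varphi_0(z)}{\delta},
\]
rounded to multiples of $\beta$. These entries are bounded in terms of $A$, so there are only $\exp(O(\delta^{-s}))$ possible records.

We claim that functions with the same record form a $1$-cluster. In the rest of the proof, the hidden constants depend on $A$ and $d$ but not on $\beta$. Let $x$ and $z$ be as above. The local norms at $z$ of all members are equivalent up to constant factors, so $\|x-z\|_{\varphi,z}=O(\beta)$ for each member $\varphi$. By Lemma~\ref{lem:stable}$(i)$, in passing from $z$ to $x$, the covariance changes by a factor $1\pm O(\beta)$ and the mean moves by $O(\beta)$ in the dual norm. By parts $(i)$ and $(ii)$, every subgradient of $\varphi$ along the segment from $z$ to $x$ is within $O(1)$ of $\by_\varphi(z)$, and hence of $\by_0(z)$. Integrating along the segment gives
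\[
 \varphi(x)=\varphi(z)+\by_0(z)\cdot(x-z)+O(\beta\delta).
\]
The middle term is the same for all members. Therefore two functions with the same record satisfy the three cluster conditions at $x$ with parameter $O(\beta)$. Choosing $\beta$ small proves the claim.
\end{proof}

By Lemma~\ref{lem:stable}$(iv)$, the set of all normalized functions is an $O(1)$-cluster at scale $1/2$. By part $(iii)$, a $1$-cluster at scale $\delta$ is an $O(1)$-cluster at scale $\delta/2$. Apply Lemma~\ref{lem:refine} successively at the scales $2^{-1},\dots,2^{-L}$. The logarithm of the final number of clusters is $\sum_{i\le L}O(2^{is})=O(2^{Ls})$. This proves Theorem~\ref{thm:main}$(ii)$.

\section{Applications and Lower Bounds}\label{sec:apps}

All of our lower bounds use the grids of Section~\ref{sec:grid}. By Lemma~\ref{lem:grid}, they therefore hold on Lipschitz graphs when $a$ is an integer.

\subsection{Approximation and Regression}

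For $b\in\{0,1\}^G$, define
\[
 \varphi_b(x)=\max_{l\in G}\Big(x\cdot y_l-\frac{\eta}{2}\|l\|^2+\frac{\eta}{4}\,b_l\Big).
\]
This function belongs to $\CC$. By Eq.~\eqref{eq:pairing}, the $l$th term at $x_k$ equals $\frac\eta2(\|k\|^2-\|k-l\|^2)+\frac\eta4 b_l$. The maximum is attained at $l=k$, so
\begin{equation}\label{eq:values}
 \varphi_b(x_k)=\frac\eta2\|k\|^2+\frac\eta4\,b_k .
\end{equation}
These $2^N$ functions are pairwise $\eta/4$ apart on $X_\delta$. Hence $H(X_\delta,\eta/5)\ge N\log2=\Omega(\delta^{-s})$.

Next take $b=0$ and $k\ne l$. The value of $\varphi_b$ at the midpoint of $x_k$ and $x_l$ is at most $\frac\eta2\|(k+l)/2\|^2$, which is at least $\eta/8$ below the average of its values at the endpoints. So no affine minorant is within $\eta/9$ of $\varphi_b$ at two grid points. At least $N$ affine functions, and thus at least $N$ ellipsoids, are needed at this accuracy. Rescaling $\delta$ by a constant completes the proof of Theorem~\ref{thm:main}.

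\begin{proof}[Proof of Theorem~\ref{thm:more}$(ii)$]
For a uniformly bounded class with Gaussian noise, the minimax squared risk is $O(\delta^2+H/n)$ whenever the class has a $\delta$-cover of size $e^H$~\cite{YaB99}. Theorem~\ref{thm:main} with $\delta=\Theta(n^{-1/(2+s)})$ gives the upper bound.

For the lower bound, use the same $\delta$, and let $\mu$ be uniform on $X_\delta$. By Eq.~\eqref{eq:values}, changing one bit of $b$ changes $\varphi_b$ at a single point of $X_\delta$, by $\eta/4$. The two resulting distributions of the data have Kullback--Leibler divergence $n\eta^2/(32N)=O(1)$. So any procedure misidentifies each bit of a uniformly random $b$ with probability $\Omega(1)$. As in Assouad's lemma, summing over the $N$ bits gives risk $\Omega(\eta^2)$.
\end{proof}

\subsection{Empirical Transport}

\begin{proof}[Proof of Theorem~\ref{thm:ot}]
The upper bound follows the duality argument of~\cite{HSM24}. Let $X$ be the support of $\mu$. Let $\mathcal U$ consist of the functions $u(x)=\min_y\,(c(x,y)-v(y))$ on $B$, with $v$ continuous, that satisfy $u(0)=0$. Put $u^c(y)=\min_{x\in X}(c(x,y)-u(x))$. Kantorovich duality expresses $T$, for any pair of measures on $X$ and $Y$, as the supremum over $u\in\mathcal U$ of the sum of the integrals of $u$ and $u^c$. Hence
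\[
 |T(\mu_n,\nu_n)-T(\mu,\nu)|\le
 \sup_{u\in\mathcal U}\Big|\int u\,d(\mu_n-\mu)\Big|+
 \sup_{u\in\mathcal U}\Big|\int u^c\,d(\nu_n-\nu)\Big| .
\]
Each function $\Lambda\|x\|^2-u(x)$ is convex and uniformly Lipschitz on $B$, so it extends to a fixed multiple of a member of $\CC$. By Theorem~\ref{thm:main}, the class $\mathcal U$ has entropy $O(\delta^{-s})$ in the supremum norm on $X$. The map $u\mapsto u^c$ does not increase supremum distances, so the same bound holds for its image. Both classes are uniformly bounded. Dudley's entropy integral now bounds the expectation of each supremum by a constant times
\[
 \inf_{0<\gamma\le1}\Big(\gamma+n^{-1/2}\int_\gamma^1\delta^{-s/2}\,d\delta\Big)+n^{-1/2},
\]
which gives the three rates.

For the lower bounds, choose $\delta=\Theta(n^{-1/s})$ so that $2n\le N=O(n)$. By Eq.~\eqref{eq:pairing},
\begin{equation}\label{eq:cost}
 \|x_k-y_l\|^2=\alpha(k)+\alpha'(l)+\eta\,\|k-l\|^2,
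\end{equation}
where $\alpha(k)=\|x_k\|^2-\eta\|k\|^2$ and $\alpha'(l)=\|y_l\|^2-\eta\|l\|^2$. Both functions are bounded by $1$ in absolute value, and their contribution does not depend on the coupling.

First let $\mu$ and $\nu$ be uniform on the points $x_k$ and $y_k$, respectively. The last term of Eq.~\eqref{eq:cost} contributes nothing to $T(\mu,\nu)$, and the empirical averages of $\alpha$ and $\alpha'$ are unbiased. With probability at least $1-n/N\ge1/2$, the index of a given sample from $\mu$ is not the index of any sample from $\nu$. Such a sample pays at least $\eta$ per unit mass in the last term. Therefore
\[
 \EE\,T(\mu_n,\nu_n)-T(\mu,\nu)\ge\eta/2=\Omega(n^{-1/s}).
\]

For general estimators we use moment matching, as was done for full-dimensional supports in~\cite{NWR22,MNW24}. Keep $\nu$ fixed. Since $N_1$ is even, we can split $G$ into $N/2$ pairs $\{k_i^+,k_i^-\}$ at distance $1$. For $\theta\in[-1,1]^{N/2}$, let $\mu_\theta$ give mass $(1\pm\theta_i)/N$ to the point with index $k_i^\pm$. Every coupling with $\nu$ changes the index of at least $\sum_i|\theta_i|/N$ mass, and moving mass within the pairs achieves this at distance $1$. So
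\[
 T(\mu_\theta,\nu)=T(\mu_0,\nu)+\frac1N\sum_i\Big(\theta_i\big(\alpha(k_i^+)-\alpha(k_i^-)\big)+\eta\,|\theta_i|\Big).
\]
For every even $L\ge2$, there are two probability measures on $[-1,1]$ whose first $L$ moments agree, but whose means of $|\theta|$ differ by $\Omega(1/L)$~\cite{CaL11}. Take $L=2\lceil\log n\rceil$, and draw the $\theta_i$ independently from one measure or from the other. Under these two priors, the means of $T(\mu_\theta,\nu)$ differ by $\Omega(\delta/L)$. Its standard deviations are $O(N^{-1/2})$, which is $o(\delta/L)$ because $s>2$. An estimator with expected error $o(\delta/L)$ would therefore identify the prior with probability tending to one.

This is impossible. The pair in which each sample falls is uniform and independent of $\theta$. Suppose that no pair receives more than $L$ samples, which fails with probability at most $N/(L+1)!=o(1)$. Given these pairs, the probability of any outcome is a product of polynomials of degree at most $L$ in the separate $\theta_i$. Its average is the same under both priors. Thus the two laws of the data have total variation distance $o(1)$.
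\end{proof}

\subsection{Entropic Regularization}

\begin{proof}[Proof of Theorem~\ref{thm:more}$(i)$]
By duality, an optimal coupling $\pi$ is supported on the graph of $\partial\varphi$ for a function of the form $\varphi(x)=\max_{y\in B}(x\cdot y-v(y))$. After adding a constant, $\varphi\in\CC$. Use the ellipsoids of Theorem~\ref{thm:main}$(i)$, with $\delta=\eps$, to divide the support of $\mu$ into $M=O(\eps^{-s})$ Borel blocks.

We use a block approximation, as in~\cite{CPT23,EN24}. Draw $(x,y)$ from $\pi$, and then draw $(x',y')$ from $\pi$ conditioned on $x'$ lying in the block of $x$. The law of $(x,y')$ is a coupling of $\mu$ and $\nu$. By symmetry, its cost exceeds that of $\pi$ by
\[
 2\,\EE\big[x\cdot(y-y')\big]=\EE\big[(x-x')\cdot(y-y')\big]\le\eps .
\]
Since $x$ and $y'$ are independent given the block, their mutual information is at most $\log M$. Hence $T_\eps-T\le\eps+\eps\log M\le s\,\eps\log(1/\eps)+O(\eps)$.

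For the lower bound, take the uniform measures on the two grids, with $\eta=\eps$. A coupling is a pair $(k,l)$ of uniformly distributed indices. Writing $h$ for Shannon entropy, their mutual information is at least $\log N-h(l-k)$. By Eq.~\eqref{eq:cost} and the Gibbs inequality,
\[
 \frac{T_\eps-T}{\eps}
 \ \ge\ \log N+\min_{(k,l)}\Big(\EE\|l-k\|^2-h(l-k)\Big)
 \ \ge\ \log N-\log\sum_{z\in\mathbb Z^d}e^{-\|z\|^2}.
\]
The right side is $s\log(1/\eps)-O(1)$.
\end{proof}

\section{Derivation of the Exponent}\label{sec:exponent}

Let $g$ be the continuous piecewise linear function with $g(0)=a$ and slope $-\tau_j$ on $[j-1,j]$ for each integer $j$. Then $g(x)=a-x$ for $x\le0$, and $g(d)=a-s$. We claim that
\begin{equation}\label{eq:g}
 2g(k)=g(k-a)=(1-f)\,g(k-m)+f\,g(k-m-1)\qquad\text{for integers }k\ge0 .
\end{equation}
The second equality is linear interpolation. The first holds at $k=0$, and by Eq.~\eqref{eq:tau} its two sides decrease by the same amount from $k-1$ to $k$.

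By induction, Eq.~\eqref{eq:g} gives $g(k)>0$ for all $k$, and so $s<a$. If $a<d$, then $d\ge m+1$. We have $\tau_j=1/2$ for $1\le j\le m$. Also $\tau_{m+1}$ equals $(1+f)/4$ if $m\ge1$ and $f/(1+f)$ if $m=0$, so it lies strictly between $f/2$ and $1/2$. This proves that $a/2<s<\min(a,d/2)$.

\subsection{Integer Dimensions}

We first prove Lemma~\ref{lem:exponent} when $a$ is an integer, with $d=qa+r$ as in Eq.~\eqref{eq:integer}. Let $W=\{2^{-i}:0\le i\le q\}$. Choose $w\in W$ at random, taking $w=1$ with probability $2^{-q}$ and $w=2^{-i}$ with probability $2^{i-1-q}$ for $1\le i\le q$. Then $\EE\,w=(q+2)\,2^{-q-1}$.

The function $u\mapsto\EE\,h_w(u)$ on $[0,1]$ is piecewise linear and vanishes at both endpoints. Its breakpoints are among the values $u=2^{-j}$ with $1\le j\le q+1$. At such a point, $h_w(u)=u$ if $w\ge2u$, which has probability $2^{j-1-q}$, and $h_w(u)=0$ otherwise. Hence $\EE\,h_w(u)\le2^{-q-1}$ for all $u$. It follows that
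\[
 \EE\,V(t,w)\le a-a(q+2)\,2^{-q-1}+d\,2^{-q-1}=s .
\]
So some $w\in W$ satisfies $V(t,w)\le s$, as required.

\subsection{Fractional Dimensions}

Now let $0<f<1$, and take $W=\{\tau_0,\dots,\tau_d\}$. Sort the shape so that $t_1\ge\dots\ge t_d$, and put $t_j=1$ for $j\le0$. Let $R$ be the continuous piecewise linear function on $(-\infty,d]$ with $R(d)=0$ and slope $-t_j$ on $[j-1,j]$. For integers $0\le k\le d$, define
\[
 v_k=a+2R(k)-R(k-a).
\]
Consider $w=t_{k-m}$. The term $h_w(t_j)$ vanishes for $j\le k-m$. It is at most $w-t_j$ for $k-m<j\le k$, and it is at most $t_j$ for $j>k$. (If the middle range contains indices $j\le0$, then $w=t_j=1$ for these, and they contribute nothing.) Since $R(k-a)=R(k-m)+fw$, we obtain
\begin{equation}\label{eq:cut}
 V(t,t_{k-m})\ \le\ a(1-w)+mw-\big(R(k-m)-R(k)\big)+R(k)\ =\ v_k .
\end{equation}

Let $J$ be the smallest set of integers that contains $d$ and that contains $k-m$ and $k-m-1$ whenever it contains a positive $k$. Let $v$ be the minimum of $v_k$ over $k=0$ and the positive $k\in J$. Define
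\[
 \Delta(x)=a-v+R(x)-g(x).
\]
For $x\le0$ we have $\Delta(x)=R(0)-v=v_0-v\ge0$. For positive $k\in J$, Eq.~\eqref{eq:g} gives
\begin{equation}\label{eq:delta}
 2\Delta(k)-(1-f)\,\Delta(k-m)-f\,\Delta(k-m-1)=v_k-v\ge0 .
\end{equation}
By induction on increasing $k$, we get $\Delta\ge0$ on $J$. (When $m=0$, combine the first two terms.) In particular, $s-v=\Delta(d)\ge0$.

Both $f$ and $1-f$ are positive. So Eq.~\eqref{eq:delta} also shows that $\Delta(k-m)$ and $\Delta(k-m-1)$ are $O(\Delta(k))$ for positive $k\in J$. Descending from $d$, we conclude that $0\le\Delta(k)\le C_1(s-v)$ for all $k\in J$, where $C_1>0$ depends only on $a$ and $d$.

Finally, choose $k$ attaining the minimum $v$, and let $w=t_{k-m}$. If $k=0$, then $w=1\in W$. Otherwise,
\[
 \dist(w,W)\le|t_{k-m}-\tau_{k-m}|=|\Delta(k-m-1)-\Delta(k-m)|\le C_1(s-v).
\]
In both cases, Eq.~\eqref{eq:cut} gives $V(t,w)\le v\le s-\dist(w,W)/C_1$. This completes the proof of Lemma~\ref{lem:exponent}.

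\section{Concluding Remarks}

We have determined how well convex functions can be approximated on a set about which only its dimension is known. The exponent depends on the ambient dimension as well. For a fixed $a$, it increases from the smooth value $a/2$ toward the Lipschitz value $a$ as $d$ grows. So a rough set in a space of high dimension loses almost all of the benefit of convexity.

Our extremal set depends on the accuracy, as is natural for bounds that depend only on $a$, $d$ and $K$. A single set serves for all accuracies at the price of a polylogarithmic factor. Take the closure of the union of the grids $X_{2^{-i}}$ for large $i$, with the $i$th scaled by $i^{-2/a}$. This set is $a$-dimensional for a suitable $K$, because $\sum_i i^{-2}$ converges, and the scaling changes the accuracy at which each grid is extremal by only a polylogarithmic factor.

Some questions remain. Our lower bounds place the second measure on a set of possibly larger dimension. If both measures are $a$-dimensional, the upper bounds still apply, but we do not know the sharp exponent. It would also be interesting to find the exponent for $C^{1,\gamma}$ manifolds with $0<\gamma<1$, and to remove the logarithmic gap for general estimators in Theorem~\ref{thm:ot}.

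\begin{thebibliography}{99}
\bibitem{AbM18} A. Abdelkader and D. M. Mount. Economical Delone sets for approximating convex bodies. In \emph{Proc. 16th Scand. Sympos. Workshops Algorithm Theory}, 2018.
\bibitem{AbM23} A. Abdelkader and D. M. Mount. Smooth distance approximation. In \emph{Proc. 31st Annu. European Sympos. Algorithms}, 2023.
\bibitem{Bal22} G. Bal\'azs. Adaptively partitioning max-affine estimators for convex regression. In \emph{Proc. AISTATS}, 2022.
\bibitem{Bro76} E. M. Bronshtein. $\eps$-entropy of convex sets and functions. \emph{Siberian Math. J.}, 17, 1976.
\bibitem{BuE15} S. Bubeck and R. Eldan. The entropic barrier: A simple and optimal universal self-concordant barrier. In \emph{Proc. COLT}, 2015.
\bibitem{CaL11} T. T. Cai and M. G. Low. Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.}, 39, 2011.
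\bibitem{CPT23} G. Carlier, P. Pegon, and L. Tamanini. Convergence rate of general entropic optimal transport costs. \emph{Calc. Var. Partial Differential Equations}, 62, 2023.
\bibitem{CRL20} L. Chizat, P. Roussillon, F. L\'eger, F.-X. Vialard, and G. Peyr\'e. Faster Wasserstein distance estimation with the Sinkhorn divergence. In \emph{Proc. NeurIPS}, 2020.
\bibitem{Dud74} R. M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. \emph{J. Approx. Theory}, 10, 1974.
\bibitem{EN24} S. Eckstein and M. Nutz. Convergence rates for regularized optimal transport via quantization. \emph{Math. Oper. Res.}, 49, 2024.
\bibitem{HSM24} S. Hundrieser, T. Staudt, and A. Munk. Empirical optimal transport between different measures adapts to lower complexity. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 60, 2024.
\bibitem{KiS16} A. K. H. Kim and R. J. Samworth. Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.}, 44, 2016.
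\bibitem{Kla06} B. Klartag. On convex perturbations with a bounded isotropic constant. \emph{Geom. Funct. Anal.}, 16, 2006.
\bibitem{LoV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 30, 2007.
\bibitem{MNW24} T. Manole and J. Niles-Weed. Sharp convergence rates for empirical optimal transport with smooth costs. \emph{Ann. Appl. Probab.}, 34, 2024.
\bibitem{Min62} G. J. Minty. Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.}, 29, 1962.
\bibitem{NWR22} J. Niles-Weed and P. Rigollet. Estimation of Wasserstein distances in the spiked transport model. \emph{Bernoulli}, 28, 2022.
\bibitem{YaB99} Y. Yang and A. Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.}, 27, 1999.
\end{thebibliography}

\end{document}
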